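\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\bG}{\mathbf G}
\newcommand{\Ql}{\overline{\mathbb Q}_{\ell}}
\newcommand{\Zl}{\overline{\mathbb Z}_{\ell}}
\newcommand{\Fl}{\overline{\mathbb F}_{\ell}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\EP}{\mathrm{EP}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\der}{\mathrm{der}}
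\newcommand{\ad}{\mathrm{ad}}

\title[Tame parameters and depth zero]{Tame Langlands parameters and depth zero representations over local function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a tamely ramified connected reductive group over a local field $F$ of characteristic $p>0$. We show that an irreducible representation of $G(F)$ has depth zero if and only if its Genestier-Lafforgue parameter is trivial on wild inertia. There is no restriction on $p$, on the residue field, or on how the representation is constructed. The proof globalizes supercuspidal representations over the projective line with a single auxiliary place, by means of an exact multiplicity formula valid in every characteristic.
\end{abstract}

\maketitle

\section{\bf Statement of Results}

We determine which representations of a tamely ramified reductive group over a local function field have a tamely ramified Langlands parameter.

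\begin{thm} \label{T:main}
Fix the following:
\begin{itemize}
\item a non-archimedean local field $F$ of characteristic $p>0$, with Weil group $W_F$ and wild inertia subgroup $P_F$;
\item a connected reductive $F$-group $G$ which splits over a tamely ramified extension of $F$;
\item an irreducible smooth representation $\pi$ of $G(F)$, with Genestier-Lafforgue parameter $\phi_\pi: W_F \longrightarrow {}^LG$.
\end{itemize}
Then the following are equivalent:
\begin{itemize}
\item[(i)] $\pi$ has depth zero;
\item[(ii)] $\phi_\pi$ is tame, i.e. trivial on $P_F$.
\end{itemize}
\end{thm}

Some comments on the statement are in order.
\begin{itemize}
\item[-] Condition (i) means that $\pi$ has a nonzero vector fixed by the pro-$p$ radical $G_{x,0+}$ of a parahoric subgroup $G_{x,0}$. In (ii), we take ${}^LG = G^\vee \rtimes \Delta$, where $\Delta$ is the quotient of the Galois group which acts faithfully on the based root datum.
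\item[-] We do not assume that $G$ is quasi-split, that $p$ or the residue field is large, or that supercuspidal representations are compactly induced.
\item[-] By Li-Huerta \cite{LH}, the parameter of Genestier-Lafforgue \cite{GeL} agrees with that of Fargues-Scholze \cite{FS}. The latter also exists over $p$-adic fields, but we prove nothing in that case.
\item[-] The theorem is not a special case of an equality of depths, since such an equality fails for small $p$. For example, when $p=2$, a simple supercuspidal representation of $\SL_2(F)$ has depth $1/2$ and its parameter has depth $1/3$.
\end{itemize}

The implication (i) $\Rightarrow$ (ii) is known in considerable generality, by work of Eteve \cite{E} and Dat-Lanard \cite{DL}. We include a short proof, in the spirit of \cite{DL}, which covers all the groups above. The new part is (ii) $\Rightarrow$ (i). For $\GL_n$, it can be read off from the local Langlands correspondence. For general groups, the closest earlier result known to us is due to Gan-Harris-Sawin \cite{GHS}. For unramified $G$, and excluding very small residue fields, they show that $\phi_\pi$ is wildly ramified if $\pi$ is compactly induced from a subgroup subject to a size condition. The idea of playing a globalization over $\mathbb P^1$ against the tame fundamental group of $\mathbb G_m$ is theirs. Feng \cite{Fe} has used congruences to study the parameters of toral supercuspidal representations. Both approaches start from an explicit construction of $\pi$. Theorem \ref{T:main} needs none, and so applies for instance to every representation of $E_8(F)$ in characteristic $2$, $3$ or $5$.

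\vskip 5pt

Our main tool is a globalization theorem for certain sums of supercuspidal representations. Call an admissible representation $\Sigma$ of $G(F)$ \emph{$p'$-projective} if the following holds: for every open compact subgroup $L$ and every open normal pro-$p$ subgroup $U \subset L$, the character of $L/U$ on $\Sigma^U$ vanishes at all elements whose order is not a power of $p$. If $\Sigma$ is a finite direct sum of irreducible supercuspidal representations, let $d(\Sigma)$ be the sum of their formal degrees, counted with multiplicity. For an irreducible representation $\pi$ of a semisimple group, put $\EP(\pi) = \sum_i (-1)^i \dim \Ext^i(\mathbf 1, \pi)$.

\begin{thm} \label{T:mult}
Fix the following:
\begin{itemize}
\item a global function field $k$ of characteristic $p$, with ring of adeles $\A$;
\item a simply connected semisimple $k$-group $\bG$;
\item a nonempty finite set $S$ of places of $k$, and a place $\infty \notin S$;
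\item a finite-dimensional smooth representation $\tau$ of an open compact subgroup $K \subset \bG(\A^{S,\infty})$;
\item a $p'$-projective representation $\Sigma$ of $\bG(k_\infty)$ which is a finite direct sum of irreducible supercuspidal representations.
\end{itemize}
Give $\bG(k_S)$ its Euler-Poincar\'e measure, give $\bG(k_\infty)$ and $\bG(\A^{S,\infty})$ any Haar measures, and give $\bG(\A)$ the product measure. Then
\begin{multline*}
\sum_{\Pi} m(\Pi) \cdot \EP(\Pi_S) \cdot \dim \Hom_{\bG(k_\infty)}(\Sigma, \Pi_\infty) \cdot \dim \Hom_K(\tau, \Pi^{S,\infty}) \\
= \vol(\bG(k) \backslash \bG(\A)) \cdot d(\Sigma) \cdot \frac{\dim \tau}{\vol(K)},
\end{multline*}
where $\Pi$ runs over the cuspidal representations of $\bG(\A)$ and $m(\Pi)$ is the multiplicity of $\Pi$ in the space of cusp forms.
\end{thm}

The Euler-Poincar\'e measure is a nonzero real multiple of a Haar measure; we recall it in \S \ref{SS:buildings}. The right hand side is thus the identity term of the trace formula. In small characteristic, the other terms of the trace formula are hard to control, and we use the homology of arithmetic groups instead.

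\begin{cor} \label{C:P1}
Let $k = \F_q(t)$ and $F = k_\infty$. Let $G$ be a simply connected semisimple $F$-group which splits over a tamely ramified extension, and let $\Sigma \neq 0$ be a $p'$-projective finite direct sum of irreducible supercuspidal representations of $G(F)$. Then there exist
\begin{itemize}
\item a semisimple group scheme $\bG$ over $\F_q[t,t^{-1}]$ with $\bG_{k_\infty} \cong G$, whose quasi-split inner form splits over $\F_{q^m}(t^{1/n})$ for some $m$ and some $n$ dividing $q^m-1$;
\item a cuspidal representation $\Pi$ of $\bG(\A)$ such that $\Pi_\infty$ is a summand of $\Sigma$, $\Pi_0$ has the same supercuspidal support as the trivial representation, and $\Pi_v$ is $\bG(\mathcal O_v)$-spherical for all $v \neq 0, \infty$.
\end{itemize}
\end{cor}

Poincar\'e series globalize any single supercuspidal representation with only tame ramification elsewhere \cite[Theorem 1.1]{GaL}, but the total degree of the auxiliary places then depends on the representation. For us it is essential to have just one auxiliary place, of degree one. The price is that we cannot say which summand of $\Sigma$ is globalized.

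This turns out to be enough. If $G$ is a minimal counterexample to (ii) $\Rightarrow$ (i), then all representations of positive depth with tame parameter are supercuspidal. Tameness is preserved by congruences modulo every prime $\ell \neq p$, so a suitable sum of these representations is $p'$-projective. Corollary \ref{C:P1} then gives a cuspidal representation whose Galois representation is a tame local system on $\mathbb G_m$. Such a local system is determined by its restriction at $0$, and this forces the cuspidal representation to be trivial.

\vskip 5pt

In \S \ref{S:appl}, we draw the following consequences.
\begin{itemize}
\item The depth zero projector is given by excursion operators, and Theorem \ref{T:main} also holds for representations over $\Fl$ (Corollary \ref{C:modl}).
\item Whether a local component of a cuspidal representation has depth zero depends only on the near equivalence class (Corollary \ref{C:near}).
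\item Gross's formula for the number of cuspidal representations with prescribed Steinberg and simple supercuspidal components holds over every function field (Corollary \ref{C:gross}).
\end{itemize}

\section{\bf Proof of Theorem \ref{T:mult}} \label{S:mult}

Put $\Gamma = \bG(k)$ and $G_S = \bG(k_S)$. All homology has complex coefficients. If $\Lambda$ is a group and $M$ is a $\C[\Lambda]$-module with $H_*(\Lambda, M)$ finite-dimensional, we write
\[ \chi(\Lambda, M) = \sum_i (-1)^i \dim H_i(\Lambda, M). \]
Consider the representation
\[ W = \Sigma \otimes \ind_K^{\bG(\A^{S,\infty})} \tau \]
of $\bG(\A^S)$, where $\ind$ denotes compact induction. We shall show that both sides of the formula in Theorem \ref{T:mult} are equal to $\chi(\Gamma, W)$.

\subsection{\bf Buildings.} \label{SS:buildings}
Let $X$ be the Bruhat-Tits building of $G_S$. It is a contractible polysimplicial complex. Since $\bG$ is simply connected, a closed chamber is a fundamental domain for $G_S$, and the stabilizer $G_f$ of a facet $f$ fixes $f$ pointwise. The Euler-Poincar\'e measure on $G_S$ is
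\[ \mu = \sum_f (-1)^{\dim f} \frac{dg}{\vol(G_f, dg)}, \]
where $f$ runs over the facets of a closed chamber. It is nonzero by \cite[\S 3.4]{S1}.

By an \emph{arithmetic group} we mean a subgroup $\Lambda$ of finite index in $\Gamma \cap L$, for some open compact subgroup $L \subset \bG(\A^S)$. Such a group is residually finite. By reduction theory \cite{H1}, it is a lattice in $G_S$, and the set $\Gamma \backslash \bG(\A^S)/L$ is finite. The stabilizers $\Lambda_f$ are finite, and
\begin{equation} \label{E:covol}
\mu(\Lambda \backslash G_S) = \sum_{f \in \Lambda \backslash X} \frac{(-1)^{\dim f}}{|\Lambda_f|},
\end{equation}
where the sum over the orbits of facets converges absolutely. We say that $\Lambda$ is \emph{$p'$-torsion-free} if all its finite subgroups are $p$-groups.

Let $\mathcal T$ be the Tits building of $\bG$ over $k$, whose simplices are the proper parabolic $k$-subgroups, and let $a$ be the $k$-rank of $\bG$. By the Solomon-Tits theorem, the reduced homology of $\mathcal T$ is concentrated in degree $a-1$, where it is the Steinberg module $\St$ of $\Gamma$. If $a=0$, then $\mathcal T$ is empty and $\St = \C$.

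\subsection{\bf The Steinberg module.}
The results of this subsection are due to Serre for $\SL_2$ \cite[II.2.9]{S2}. The method of proof is that of Brown \cite{Br} and Quillen \cite{Q}. To apply it over the imperfect field $k$, we need a theorem of Gille \cite{Gi}: since $\bG$ is simply connected and $[k:k^p] \leq p$, every subgroup of $\bG(k)$ consisting of unipotent elements lies in the unipotent radical of a parabolic $k$-subgroup.

\begin{lemma} \label{L:sing}
Let $\Lambda$ be a $p'$-torsion-free arithmetic group, and let $X_\Lambda \subset X$ be the subcomplex of facets $f$ with $\Lambda_f \neq 1$. Then the reduced homology groups of $X_\Lambda$ and $\mathcal T$ are isomorphic as $\Lambda$-modules.
\end{lemma}

\begin{proof}
For a group $B$, let $\mathcal S(B)$ be the poset of its nontrivial finite $p$-subgroups. We compare both spaces with $\mathcal S(\Lambda)$.

The assignment $f \mapsto \Lambda_f$ is an equivariant order-reversing map from the facets of $X_\Lambda$ to $\mathcal S(\Lambda)$. For $U \in \mathcal S(\Lambda)$, the facets with $\Lambda_f \supset U$ are those of the fixed complex $X^U$. This complex is nonempty and convex, hence contractible. By \cite[Prop. 1.6]{Q}, the map is a homotopy equivalence.

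Next, consider the poset of pairs $(U,Q)$, where $U \in \mathcal S(\Lambda)$ and $Q$ is a proper parabolic $k$-subgroup with $U \subset Q(k)$. It projects equivariantly to $\mathcal S(\Lambda)$ and to the poset of simplices of $\mathcal T$. By \cite[Prop. 1.7]{Q}, both projections are homotopy equivalences if all their fibres are contractible.

The fibre over $U$ is the fixed complex $\mathcal T^U$. By Gille's theorem, $U$ lies in the unipotent radical $N_0$ of a parabolic $k$-subgroup $Q_0$, which is proper as $U \neq 1$. Let $x_0$ be an interior point of the simplex $Q_0$. A parabolic subgroup opposite to $Q_0$ meets $N_0$ trivially, so no point of $\mathcal T^U$ is antipodal to $x_0$. Every point of $\mathcal T^U$ is therefore joined to $x_0$ by a unique geodesic, which lies in $\mathcal T^U$. Hence $\mathcal T^U$ is contractible (cf. \cite[\S 2.2]{S3}).

The fibre over $Q$ is $\mathcal S(\Lambda \cap Q(k))$. Let $\mathcal U$ be the poset of nontrivial locally finite $p$-subgroups of $\Lambda \cap Q(k)$. The nontrivial finite subgroups of any member of $\mathcal U$ form a nonempty directed set. So the inclusion $\mathcal S(\Lambda \cap Q(k)) \subset \mathcal U$ is a homotopy equivalence, again by \cite[Prop. 1.6]{Q}. Let $N$ be the unipotent radical of $Q$ and put $R = \Lambda \cap N(k)$. This group is nontrivial, as $S$ is nonempty. It is nilpotent of $p$-power exponent, hence locally finite, and it is normal in $\Lambda \cap Q(k)$. The inclusions $U \subset UR \supset R$ now contract $\mathcal U$.
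\end{proof}

\begin{prop} \label{P:free}
Let $\Lambda$ be a $p'$-torsion-free arithmetic group.
\begin{itemize}
\item[(i)] There is a bounded complex of finitely generated free $\C[\Lambda]$-modules whose only nonzero homology is $\St$, in degree $a$.
\item[(ii)] One has $\chi(\Lambda, \St) = (-1)^a \cdot \mu(\Lambda \backslash G_S)$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Take the relative chain complex $C_*(X, X_\Lambda)$. Its homology is as stated, by Lemma \ref{L:sing} and the contractibility of $X$. Its terms are free, with one generator for each orbit of facets with trivial stabilizer. There are finitely many such orbits, since (\ref{E:covol}) converges absolutely.

(ii) Let $n(\Lambda)$ be the number of these orbits, counted with the signs $(-1)^{\dim f}$. By (i), $\chi(\Lambda, \St) = (-1)^a n(\Lambda)$. Choose a decreasing sequence of normal subgroups $\Lambda_j$ of finite index in $\Lambda$, with trivial intersection. Restricting the complex in (i) to $\Lambda_j$ gives $\chi(\Lambda_j, \St) = [\Lambda : \Lambda_j] \cdot \chi(\Lambda, \St)$. Hence
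\[ n(\Lambda) = \frac{n(\Lambda_j)}{[\Lambda:\Lambda_j]} = \sum_{\substack{f \in \Lambda \backslash X \\ \Lambda_f \cap \Lambda_j = 1}} \frac{(-1)^{\dim f}}{|\Lambda_f|}. \]
As $j \to \infty$, the last sum tends to (\ref{E:covol}).
\end{proof}

We now allow arbitrary torsion, and compensate with a condition on the coefficients.

\begin{lemma} \label{L:coeff}
Let $L = L_\infty \times L'$ be an open compact subgroup of $\bG(k_\infty) \times \bG(\A^{S,\infty})$, and let $U$ be an open normal pro-$p$ subgroup of $L_\infty$. Let $V = V_\infty \otimes V'$ be a finite-dimensional smooth representation of $(L_\infty/U) \times L'$. Assume that the character of $V_\infty$ is supported on the elements of $p$-power order in $L_\infty/U$. Then, for $\Lambda = \Gamma \cap L$, the homology $H_*(\Lambda, \St \otimes V)$ is finite-dimensional and
\[ \chi(\Lambda, \St \otimes V) = (-1)^a \cdot \dim V \cdot \mu(\Lambda \backslash G_S). \]
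\end{lemma}

\begin{proof}
Let $\Lambda_1$ be the group of elements of $\Lambda$ which lie in $U$ at $\infty$ and act trivially on $V'$. It is normal of finite index in $\Lambda$. It is $p'$-torsion-free, as it embeds in $U$. Thus $H_*(\Lambda_1, \St)$ is a finite-dimensional representation of $\Lambda/\Lambda_1$. Let $\lambda(g)$ be the alternating sum of the traces of $g \in \Lambda/\Lambda_1$ on it. Since $H_*(\Lambda, \St \otimes V) = (H_*(\Lambda_1, \St) \otimes V)_{\Lambda/\Lambda_1}$, we have
\[ \chi(\Lambda, \St \otimes V) = \frac{1}{[\Lambda:\Lambda_1]} \sum_{g \in \Lambda/\Lambda_1} \lambda(g) \cdot \tr(g \,|\, V). \]

Suppose that $g \neq 1$ and $\tr(g \,|\, V) \neq 0$. Then the image of $g$ in $L_\infty/U$ has $p$-power order. So the preimage $\Lambda_2 \subset \Lambda$ of $\langle g \rangle$ embeds in a pro-$p$ subgroup of $L_\infty$, and is $p'$-torsion-free. Apply Proposition \ref{P:free}(i) to $\Lambda_2$ and take $\Lambda_1$-coinvariants. Up to a shift, this exhibits $H_*(\Lambda_1, \St)$ as the homology of a bounded complex of finitely generated free $\C[\langle g \rangle]$-modules. Hence $\lambda(g) = 0$.

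Only the term $g=1$ remains, and Proposition \ref{P:free}(ii) for $\Lambda_1$ gives the result.
\end{proof}

\subsection{\bf The spectral side.}
The complex $C_*(X) \otimes W$ is a resolution of $W$. Its terms are sums of the representations
\[ M_f = \C[G_S/G_f] \otimes W \]
of $\bG(\A)$, with $f$ running over the facets of a closed chamber. As $\bG$ is semisimple, $\Sigma$ is a finitely generated projective smooth representation. So $M_f$ is a direct summand of a finite sum of modules $\C[\bG(\A)/L]$, with $L$ open compact. Since $\Gamma$ acts on $\bG(\A)/L$ with finite stabilizers, $M_f$ is a projective $\C[\Gamma]$-module. Therefore $(C_*(X) \otimes W)_\Gamma$ computes $H_*(\Gamma, W)$.

By Frobenius reciprocity, the dual of $(M_f)_\Gamma$ is the space of $\bG(\A)$-maps from $M_f$ to the smooth functions on $\Gamma \backslash \bG(\A)$. The functions in the image of such a map have vanishing constant terms, because the proper Jacquet modules of $\Sigma$ are zero. They are thus cusp forms, and the space of cusp forms is admissible and semisimple \cite[\S 5]{BJ}. It follows that $(M_f)_\Gamma$ has finite dimension
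\[ \sum_\Pi m(\Pi) \cdot \dim \Pi_S^{G_f} \cdot \dim \Hom_{\bG(k_\infty)}(\Sigma, \Pi_\infty) \cdot \dim \Hom_K(\tau, \Pi^{S,\infty}). \]
Finally, $C_*(X)$ is a projective resolution of the trivial representation of $G_S$, so that
\[ \EP(\Pi_S) = \sum_f (-1)^{\dim f} \dim \Pi_S^{G_f}. \]
Hence $\chi(\Gamma, W)$ is the left hand side of the formula in Theorem \ref{T:mult}.

\subsection{\bf The geometric side.}
We first use supercuspidality to bring in the Steinberg module.

\begin{lemma} \label{L:shift}
One has $\chi(\Gamma, W) = (-1)^a \cdot \chi(\Gamma, \St \otimes W)$.
\end{lemma}

\begin{proof}
In the exact sequence
\[ 0 \longrightarrow \St \longrightarrow C_{a-1}(\mathcal T) \longrightarrow \cdots \longrightarrow C_0(\mathcal T) \longrightarrow \C \longrightarrow 0, \]
each $C_i(\mathcal T)$ is a sum of modules $\C[\Gamma/Q(k)]$, with $Q$ a proper parabolic $k$-subgroup. By Shapiro's lemma, it suffices to show that $H_*(Q(k), W) = 0$. For this, it is enough that $H_*(N(k), W) = 0$, where $N$ is the unipotent radical of $Q$. As $N(k)$ is locally finite, its higher homology vanishes. It remains to see that $W_{N(k)} = 0$.

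Let $u \otimes w \in W$ be a pure tensor with $u \in \Sigma$, and let $N_w \subset N(k)$ be the stabilizer of $w$. Since $S$ is nonempty, $N(k)$ is dense in $N(\A^S)$. Hence $N_w$ is dense in $N(k_\infty)$. By supercuspidality, $u = \sum_i (n_i - 1) u_i$ with $n_i \in N(k_\infty)$ and $u_i \in \Sigma$. By smoothness, we may take $n_i \in N_w$. Then $u \otimes w = \sum_i (n_i - 1)(u_i \otimes w)$.
\end{proof}

By Schneider-Stuhler \cite[Theorem II.3.1]{SS}, $\Sigma$ has a finite resolution whose term in degree $i$ is
\[ \bigoplus_{\dim c = i} \ind_{G_c}^{\bG(k_\infty)} \Sigma^{U_c}. \]
Here $c$ runs over the facets of a closed chamber in the building of $\bG(k_\infty)$, $G_c$ is the stabilizer of $c$, and $U_c$ is a suitable open normal pro-$p$ subgroup of $G_c$. We claim that
\begin{equation} \label{E:degree}
\sum_c (-1)^{\dim c} \, \frac{\dim \Sigma^{U_c}}{\vol(G_c)} = d(\Sigma).
\end{equation}
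Indeed, a finitely generated projective smooth representation is the image of an idempotent matrix over the Hecke algebra. The value at $1$ of the trace of that matrix is an additive invariant of the represent. It equals $\dim V/\vol(L)$ for $\ind_L V$ with $L$ open compact, and it equals the formal degree for an irreducible supercuspidal representation. This gives (\ref{E:degree}).

Put $L_c = G_c \times K$ and $V_c = \Sigma^{U_c} \otimes \tau$. Then $W$ has a resolution by the representations $\ind_{L_c}^{\bG(\A^S)} V_c$. For $g \in \Gamma \backslash \bG(\A^S)/L_c$, let $\Lambda_{c,g} = \Gamma \cap g L_c g^{-1}$, and let ${}^gV_c$ be the conjugate representation of $g L_c g^{-1}$. Mackey's formula and Shapiro's lemma give
\[ H_*\big(\Gamma, \St \otimes \ind_{L_c}^{\bG(\A^S)} V_c\big) = \bigoplus_g H_*(\Lambda_{c,g}, \St \otimes {}^gV_c). \]
Since $\Sigma$ is $p'$-projective, Lemma \ref{L:coeff} applies to each of these finitely many summands. Together with Lemma \ref{L:shift}, it yields
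\begin{align*}
\chi(\Gamma, W) &= \sum_c (-1)^{\dim c} \dim V_c \cdot \sum_g \mu(\Lambda_{c,g} \backslash G_S) \\
&= \sum_c (-1)^{\dim c} \dim V_c \cdot \frac{\vol(\Gamma \backslash \bG(\A))}{\vol(G_c) \cdot \vol(K)}.
\end{align*}
By (\ref{E:degree}), this is the right hand side of the desired formula. Theorem \ref{T:mult} is proved.

\section{\bf Proof of Corollary \ref{C:P1}}

\subsection{\bf Globalizing the group.}
Choose $m$, and $n$ dividing $q^m-1$, such that $G$ splits over $\F_{q^m}(\!(t^{-1/n})\!)$. Put $k' = \F_{q^m}(t^{1/n})$. The extension $k'/k$ is Galois and unramified outside $\{0,\infty\}$, and its decomposition groups at $0$ and $\infty$ are both equal to $\Gal(k'/k)$. The Galois action on the based root datum of $G$ therefore defines a quasi-split $k$-group $\bG^*$, split over $k'$, such that $G$ is an inner form of $\bG^*_{k_\infty}$. Let $\xi \in H^1(k_\infty, \bG^*_\ad)$ be a class giving $G$.

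Let $\Omega$ be the quotient of the coweight lattice by the coroot lattice. For each place $v$, Kottwitz's map identifies $H^1(k_v, \bG^*_\ad)$ with the coinvariants of $\Omega$ under the decomposition group at $v$. A finitely supported family of local classes comes from $H^1(k, \bG^*_\ad)$ if and only if its sum in $\Omega_{\Gal(k'/k)}$ is zero; see \cite{Ko, BK} for function fields. So there is a global class which is $\xi$ at $\infty$, is $-\xi$ at $0$, and is trivial elsewhere.

Let $\bG$ be the corresponding inner form of $\bG^*$. It is unramified at every $v \neq 0, \infty$. Spreading out, and gluing in hyperspecial models at finitely many places, we extend it to a semisimple group scheme over $\F_q[t,t^{-1}]$.

\subsection{\bf Globalizing a summand.}
Apply Theorem \ref{T:mult} with $S = \{0\}$, $K = \prod_{v \neq 0,\infty} \bG(\mathcal O_v)$ and $\tau$ trivial. The right hand side is nonzero. Hence there is a cuspidal representation $\Pi$ with a nonzero $K$-fixed vector, such that $\Pi_\infty$ is a summand of $\Sigma$ and $\EP(\Pi_0) \neq 0$. In particular, $\Ext^i(\mathbf 1, \Pi_0) \neq 0$ for some $i$. The Bernstein center then acts on $\mathbf 1$ and $\Pi_0$ by the same character, so they have the same supercuspidal support. This proves Corollary \ref{C:P1}.

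\section{\bf Parameters and Congruences} \label{S:param}

In this section, we show how tameness of the parameter gives rise to $p'$-projective representations.

\subsection{\bf Results of Genestier-Lafforgue and Fargues-Scholze.}
Let $\ell \neq p$ be a prime, and fix an isomorphism $\iota: \Ql \cong \C$. Using $\iota$ and the positive square root of $p$, one attaches to each irreducible complex representation $\pi$ of $G(F)$ a semisimple parameter $\phi_\pi : W_F \longrightarrow {}^LG(\Ql)$. We need the following properties. For (a), (b) and (c), see \cite[Theorem I.9.6]{FS} and \cite{LH}. For (d) and (e), see \cite[Th\'eor\`eme 0.1 and \S 8]{GeL} and \cite[\S 12]{La}.

\begin{itemize}
\item[(a)] If $\pi$ is a subquotient of the normalized parabolic induction of an irreducible representation $\pi_M$ of a Levi subgroup $M$, then $\phi_\pi$ is the composite of $\phi_{\pi_M}$ with the embedding of L-groups.
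\vskip 3pt
\item[(b)] For tori, $\pi \mapsto \phi_\pi$ is the usual correspondence. In general, it is compatible with products, with restriction of scalars, and with twisting by characters of $(G/G_\der)(F)$.
\vskip 3pt
\item[(c)] If $G' \to G$ induces an isomorphism of adjoint groups and $\pi'$ is an irreducible subquotient of the pullback of $\pi$, then $\phi_{\pi'}$ is the composite of $\phi_\pi$ with the dual homomorphism.
\vskip 3pt
\item[(d)] Let $K \subset G(F)$ be an open pro-$p$ subgroup, and let $\mathcal H_K(R)$ be its Hecke algebra over a ring $R$, with $K$ given volume $1$. For each representation $r$ of ${}^LG$ over $\Zl$ and each $w \in W_F$, there is a central element $z_{r,w} \in \mathcal H_K(\Zl)$, an excursion operator, which acts on $\pi^K$ by $\tr r(\phi_\pi(w))$ for every irreducible $\pi$. The same formula holds for irreducible representations over $\Fl$ and their parameters.
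\vskip 3pt
\item[(e)] Let $\bG$ be a connected reductive group over a global function field $k$, and let $\Pi$ be a cuspidal representation of $\bG(\A)$ whose central character has finite order. Then there is a continuous semisimple parameter $\sigma : \Gal(k^{\rm sep}/k) \longrightarrow {}^L\bG(\Ql)$ whose restriction to $W_{k_v}$ has semisimplification $\phi_{\Pi_v}$, for every $v$. At the places where $\bG$ has a reductive model and $\Pi_v$ is spherical for it, $\sigma$ is unramified and matches the Satake parameter of $\Pi_v$.
\end{itemize}

The image of wild inertia under a continuous $\ell$-adic representation is finite. So in (e), if $\bG$ is tamely ramified at $v$, then $\sigma$ is trivial on wild inertia at $v$ if and only if $\phi_{\Pi_v}$ is. Also, any cuspidal representation can be twisted by an everywhere unramified character so that (e) applies, and such a twist does not affect tameness.

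Let $2\rho$ be the sum of the positive roots of $G$, viewed as a cocharacter of $G^\vee$.

\begin{lemma} \label{L:triv}
The trivial representation of $G(F)$ has parameter $w \mapsto (2\rho)(|w|^{1/2}) \rtimes w$.
\end{lemma}

\begin{proof}
By (a) and (b), we may replace $G$ by a minimal Levi subgroup, and by (c), we may pass to the adjoint group. An anisotropic adjoint group is a product of restrictions of scalars of groups ${\rm PGL}_1(B)$, with $B$ a division algebra. By (b), we may assume that $G = {\rm PGL}_1(B)$. Globalize $B$ to a division algebra over a function field. The trivial representation of the resulting adelic group is cuspidal. By the Chebotarev density theorem, the Galois representation attached to it by (e) is $\bigoplus_{i=0}^{d-1} |\cdot|^{(d-1)/2 - i}$, where $d$ is the degree of $B$. Restricting it to $W_F$ gives the lemma.
\end{proof}

From now on, we assume that $G$ splits over a tamely ramified extension.

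\subsection{\bf Independence of $\ell$.}
The following lemma is also a consequence of Scholze's work \cite{Sc}, but over function fields it has a classical proof.

\begin{lemma} \label{L:indep}
Whether $\phi_\pi$ is tame does not depend on the pair $(\ell, \iota)$.
\end{lemma}

\begin{proof}
By (a), we may assume that $\pi$ is supercuspidal. By Gan-Lomel\'i \cite[Corollary 1.2]{GaL}, $\pi$ is a local component of a cuspidal representation $\Pi$ of a global form $\bG$ of $G$. After an unramified twist, we may assume that (e) applies to $\Pi$. The Hecke eigenvalues of $\Pi$ then lie in a number field.

Let $r$ be a faithful representation of ${}^L\bG$ over a number field. As $(\ell,\iota)$ varies, the Galois representations $r \circ \sigma$ have the same characteristic polynomials of Frobenius at almost all places. By Deligne \cite[Th\'eor\`eme 9.8]{De}, their restrictions to the Weil group at every place then have the same trace. Finally, $\phi_\pi$ is tame if and only if this trace equals $\dim r$ on $P_F$.
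\end{proof}

\subsection{\bf The tame projector.}
Recall that an element of $\mathcal H_K(\C)$ is determined by its action on the spaces $\pi^K$, for $\pi$ irreducible.

\begin{lemma} \label{L:idem}
Let $K \subset G(F)$ be an open pro-$p$ subgroup. There is a unique central idempotent $e_K \in \mathcal H_K(\C)$ which acts on $\pi^K$ by $1$ if $\phi_\pi$ is tame, and by $0$ otherwise. For every $(\ell,\iota)$, it lies in $\mathcal H_K(\Zl)$.
\end{lemma}

\begin{proof}
Fix $(\ell,\iota)$. The irreducible representations with $\pi^K \neq 0$ lie in finitely many Bernstein components. By (a) and (b), the conjugacy class of $\phi_\pi|_{P_F}$ is constant on each component. Hence there is an open normal subgroup $P' \subset P_F$ on which all these $\phi_\pi$ are trivial. Its index $m$ is a power of $p$.

Choose a closed embedding $r : {}^LG \to \GL_n$ over $\Zl$. For $w \in P_F$, put
\[ f_w(T) = \sum_{i=0}^n (-1)^i z_{\wedge^i r, w} \, T^{n-i}. \]
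By (d), this acts on $\pi^K$ by the characteristic polynomial of $r(\phi_\pi(w))$. Now set
\begin{equation} \label{E:idem}
e_K = \prod_{w} \ \prod_{\zeta^m = 1, \, \zeta \neq 1} \frac{f_w(\zeta)}{(\zeta - 1)^n},
\end{equation}
where $w$ runs over representatives of $P_F/P'$. Each $\zeta - 1$ is a unit in $\Zl$, so $e_K$ is a central element of $\mathcal H_K(\Zl)$.

If $\phi_\pi$ is tame, every factor acts on $\pi^K$ by $1$. If not, some $r(\phi_\pi(w))$ has an eigenvalue $\zeta \neq 1$ with $\zeta^m = 1$, and the corresponding factor acts by $0$. Thus $e_K$ is an idempotent with the required action. By Lemma \ref{L:indep}, it is the same element of $\mathcal H_K(\C)$ for all $(\ell,\iota)$.
\end{proof}

Let $A$ be the maximal split central torus of $G$, and let $\Xi \subset A(F)$ be the group of values of its cocharacters at a fixed uniformizer. Then $G(F)/\Xi$ has compact center, and every irreducible representation of $G(F)$ has an unramified twist which is trivial on $\Xi$.

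\begin{prop} \label{P:proj}
Let $\theta$ be a smooth character of an open pro-$p$ subgroup $J \subset G(F)$. Among the irreducible representations of $G(F)/\Xi$ which contain $\theta$, let $\mathcal C$ be either the set of those with tame parameter, or its complement. Suppose that all members of $\mathcal C$ are supercuspidal. Then $\mathcal C$ is finite, and
\[ \Sigma = \bigoplus_{\pi \in \mathcal C} \pi^{\oplus \dim \Hom_J(\theta, \pi)} \]
is $p'$-projective.
\end{prop}

\begin{proof}
Let $K = \ker \theta$, and let $e_\theta \in \mathcal H_K(\C)$ be the projector onto the $(J,\theta)$-eigenspace. According to the choice of $\mathcal C$, put $\epsilon = e_K e_\theta$ or $\epsilon = (1 - e_K) e_\theta$. This is an idempotent. It lies in $\mathcal H_K(\Zl)$ for every $(\ell,\iota)$, by Lemma \ref{L:idem} and because $[J:K]$ is a power of $p$.

Consider the finitely generated representation $\Sigma' = \C[G(F)/\Xi K] \cdot \epsilon$. For an irreducible representation $\pi$ of $G(F)/\Xi$, we have $\Hom(\Sigma', \pi) = \epsilon \cdot \pi^K$. So the irreducible quotients of $\Sigma'$ are exactly the members of $\mathcal C$. In the Bernstein decomposition, the non-supercuspidal part of $\Sigma'$ is finitely generated and has no irreducible quotient, so it is zero. The supercuspidal part is semisimple, as $G(F)/\Xi$ has compact center. Hence $\mathcal C$ is finite and $\Sigma' \cong \Sigma$.

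Let $L \subset G(F)$ be an open compact subgroup, and $U$ an open normal pro-$p$ subgroup of $L$. Fix $(\ell,\iota)$, and let $\mathcal O \subset \Zl$ be the ring of integers of a finite extension of $\mathbb Q_\ell$ containing the values of $\epsilon$. The stabilizers in $L$ of the points of $G(F)/\Xi K$ are pro-$p$ groups. Thus $\mathcal O[G(F)/\Xi K]^U$ is a direct sum of permutation modules of $L/U$ on the cosets of $p$-subgroups, and so it is a projective $\mathcal O[L/U]$-module. Its direct summand
\[ M = \mathcal O[G(F)/\Xi K]^U \cdot \epsilon \]
is also projective. It is free over $\mathcal O$, of finite rank because $M \otimes_{\mathcal O} \C \cong \Sigma^U$.

The character of a finitely generated projective $\mathcal O[L/U]$-module vanishes at all elements of order divisible by $\ell$. As $\ell \neq p$ was arbitrary, $\Sigma$ is $p'$-projective.
\end{proof}

\section{\bf Proof of Theorem \ref{T:main}} \label{S:main}

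We argue by induction on $\dim G_\der$, proving both implications together. If $G$ is a torus, the theorem follows from (b) and the preservation of depth for tamely ramified tori \cite{Yu}.

\subsection{\bf Reductions.} \label{SS:reduce}
Levi subgroups of $G$ are tamely ramified, and parabolic induction preserves depth \cite[Theorem 5.2]{MP2}. By (a) and the induction hypothesis, we therefore have:
\begin{equation} \label{E:induction}
\text{Theorem \ref{T:main} holds for all non-supercuspidal representations.}
\end{equation}
This applies to $G$, and equally to every tamely ramified group with the same adjoint group.

Choose a $z$-extension $\tilde G \to G$ whose kernel $Z$ is an induced torus split over a tamely ramified extension. Then $\tilde G_\der$ is simply connected. Put $D = \tilde G/\tilde G_\der$. For each point $x$ of the building of the adjoint group, the sequences
\begin{gather}
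1 \longrightarrow Z_{0+} \longrightarrow \tilde G_{x,0+} \longrightarrow G_{x,0+} \longrightarrow 1, \label{E:z} \\
1 \longrightarrow (\tilde G_\der)_{x,0+} \longrightarrow \tilde G_{x,0+} \longrightarrow D_{0+} \longrightarrow 1 \label{E:der}
\end{gather}
are exact (cf. \cite[\S 3]{Ka}). Let us recall why this holds for all $p$. Over the completion $\breve F$ of the maximal unramified extension, the Iwahori factorization reduces the claim to the same claim for a short exact sequence of tori. If a torus $T$ splits over a finite tame extension $\breve E/\breve F$, then $T(\breve F)_{0+}$ is the group of $\Gal(\breve E/\breve F)$-invariants in $X_*(T) \otimes (1 + \mathfrak p_{\breve E})$. This is an exact functor of $T$, since the Galois group has order prime to $p$. One descends to $F$ by Lang's theorem.

The map $\tilde G(F) \to G(F)$ is surjective, and the dual homomorphism is injective. By (\ref{E:z}) and (c), neither condition in Theorem \ref{T:main} changes when $\pi$ is pulled back to $\tilde G(F)$. So we assume from now on that $G = \tilde G$, i.e. that $G_\der$ is simply connected.

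\subsection{\bf Depth zero implies tame.} \label{SS:easy}
Suppose that $\pi$ has a nonzero vector fixed by $J = G_{x,0+}$ and that $\phi_\pi$ is not tame. After an unramified twist, $\pi$ is trivial on $\Xi$. Let $\mathcal C$ be the set of irreducible representations of $G(F)/\Xi$ which have a nonzero $J$-fixed vector and whose parameter is not tame. By (\ref{E:induction}), they are all supercuspidal. Let $\Sigma$ be the representation given by Proposition \ref{P:proj}, with $\theta$ trivial.

The space $\Sigma^J$ is a nonzero representation of the finite reductive group $G_{x,0}/J$, and its character is supported on the unipotent elements. The Steinberg character of that group vanishes at the nontrivial unipotent elements. Only the identity contributes to the inner product of these two characters, so it is positive. Thus $\Sigma^J$ contains the Steinberg representation, and has a nonzero vector fixed by a Borel subgroup. In other words, some $\pi' \in \mathcal C$ has a nonzero Iwahori-fixed vector.

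If $G_\der$ is isotropic, this contradicts the supercuspidality of $\pi'$ \cite[Prop. 6.7]{MP2}. If $G_\der$ is anisotropic, the Iwahori subgroup contains $G_\der(F)$. Then $\pi'$ is a character of $G(F)/G_\der(F) = D(F)$, and it is trivial on $D_{0+}$ by (\ref{E:der}). By Lemma \ref{L:triv}, property (b) and the case of tori, $\phi_{\pi'}$ is tame. This is again a contradiction. We have shown that (i) implies (ii).

\subsection{\bf Tame implies depth zero: the semisimple case.} \label{SS:hard}
Assume that $G$ is semisimple and simply connected, so that $\Xi$ is trivial. Suppose that $\pi$ has a tame parameter and has depth $s>0$.

By Moy-Prasad \cite{MP1, MP2}, $\pi$ contains an unrefined minimal $K$-type. This is a character $\theta$ of a pro-$p$ group $J = G_{x,s}$, and every irreducible representation containing $\theta$ has depth $s$. Let $\mathcal C$ be the set of irreducible representations which contain $\theta$ and have a tame parameter. It contains $\pi$, and by (\ref{E:induction}) all its members are supercuspidal. So Proposition \ref{P:proj} gives a nonzero $p'$-projective representation $\Sigma$ whose summands are the members of $\mathcal C$.

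Identify $F$ with $k_\infty$, where $k = \F_q(t)$, and let $\bG$ and $\Pi$ be given by Corollary \ref{C:P1}. Then $\Pi_\infty \in \mathcal C$, so $\Pi_\infty$ has positive depth and a tame parameter. This contradicts the following lemma.

\begin{lemma} \label{L:rigid}
Let $\bG$ and $\Pi$ be as in Corollary \ref{C:P1}. If the parameter of $\Pi_\infty$ is tame, then $\Pi$ is the trivial representation.
\end{lemma}

\begin{proof}
Let $\sigma$ be the global parameter given by (e). It is unramified outside $\{0,\infty\}$, and tame at $\infty$. Let
\[ \sigma_1(g) = (2\rho)(|g|^{1/2}) \rtimes g \]
be the global analog of the parameter in Lemma \ref{L:triv}. By (a) and that lemma, the restrictions of $\sigma$ and $\sigma_1$ to $W_{k_0}$ have the same semisimplification. In particular, $\sigma$ is also tame at $0$.

The maximal extension of $k$ which is unramified outside $\{0,\infty\}$ and tame at these two places is
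\[ k^t = \bigcup_{p \,\nmid\, n} \overline{\F}_q(t^{1/n}). \]
Both $\sigma$ and $\sigma_1$ factor through $\Gal(k^t/k)$, and the image of $W_{k_0}$ in this group is dense. Hence
\[ \tr r(\sigma(g)) = \tr r(\sigma_1(g)) \]
for all $g \in \Gal(k^{\rm sep}/k)$ and all representations $r$ of ${}^L\bG$.

Choose a place $v \neq 0, \infty$ at which $\bG$ is split. Taking $g$ to be a Frobenius element at $v$, we see that the Satake parameters of $\Pi_v$ and of the trivial representation are conjugate under ${}^L\bG$. As $2\rho$ is Galois-invariant, they are conjugate under $\bG^\vee$. Thus $\Pi_v$ is trivial.

The functions in $\Pi$ are then right invariant under the normal subgroup $\bG(k_v)$ of $\bG(\A)$, and hence left invariant under $\bG(k) \cdot \bG(k_v)$. This group is dense in $\bG(\A)$ by strong approximation \cite{Pr}. So the functions in $\Pi$ are constant.
\end{proof}

\subsection{\bf Tame implies depth zero: the reductive case.}
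Now let $G_\der$ be simply connected, and suppose that $\phi_\pi$ is tame. Let $\pi_1$ be an irreducible subquotient of the restriction of $\pi$ to $G_\der(F)$. By (c), its parameter is tame, so it has depth zero by \S \ref{SS:hard}. Hence, for some $x$, the space of $(G_\der)_{x,0+}$-fixed vectors in $\pi$ is nonzero.

By (\ref{E:der}), $G_{x,0+}$ acts on this space through the abelian group $D_{0+}$. Choose a character of $D_{0+}$ which occurs, and extend it to a smooth character $\omega$ of $D(F)$. Then $\pi \otimes \omega^{-1}$ has a nonzero $G_{x,0+}$-fixed vector. By \S \ref{SS:easy}, its parameter is tame.

By (b), the parameters of $\pi$ and $\pi \otimes \omega^{-1}$ differ by that of $\omega$, and $D^\vee$ embeds in the center of $G^\vee$. So the parameter of $\omega$ is tame. By the case of tori, $\omega$ is trivial on $D_{0+}$. Hence $\pi$ itself has a nonzero $G_{x,0+}$-fixed vector. This finishes the induction, and Theorem \ref{T:main} is proved.

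\section{\bf Applications} \label{S:appl}

\subsection{\bf The depth zero projector.}
The smooth representations of depth zero over $\Z[1/p]$ form a direct factor of the category of all smooth representations over $\Z[1/p]$ \cite[Appendix]{Dat}. Let $e^0$ be the corresponding central idempotent.

\begin{cor} \label{C:modl}
Let $G$ be as in Theorem \ref{T:main}. For every open pro-$p$ subgroup $K$, the image of $e^0$ in $\mathcal H_K(\Zl)$ is the polynomial {\rm (\ref{E:idem})} in excursion operators. Moreover, an irreducible representation of $G(F)$ over $\Fl$ has depth zero if and only if its parameter is tame.
\end{cor}

\begin{proof}
By Theorem \ref{T:main}, $e^0$ and $e_K$ act in the same way on $\pi^K$ for every irreducible complex representation $\pi$. This gives the first assertion.

Now let $\pi$ be irreducible over $\Fl$, with $\pi^K \neq 0$, and use the notation of the proof of Lemma \ref{L:idem}. For $w \in P'$, the identity $f_w(T) = (T-1)^n$ holds on all complex representations, and hence in $\mathcal H_K(\Zl)[T]$. So $r(\phi_\pi(w))$ is unipotent and has $p$-power order, which makes it trivial. As before, (\ref{E:idem}) then acts on $\pi^K$ by $1$ or $0$ according as $\phi_\pi$ is tame or not. The second assertion thus follows from the first.
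\end{proof}

\subsection{\bf Near equivalence.}
The next statement makes no mention of parameters.

\begin{cor} \label{C:near}
Let $\bG$ be a connected reductive group over a global function field $k$, and let $\Pi$ and $\Pi'$ be cuspidal representations of $\bG(\A)$ which are isomorphic at almost all places. Let $v$ be any place at which $\bG$ splits over a tamely ramified extension. Then $\Pi_v$ has depth zero if and only if $\Pi'_v$ does.
\end{cor}

\begin{proof}
By weak approximation, the two central characters agree on the maximal split central torus. After a common unramified twist, (e) therefore gives parameters $\sigma$ and $\sigma'$. By the Chebotarev density theorem, these have the same trace in a faithful representation of ${}^L\bG$. So one is tame at $v$ if and only if the other is, and Theorem \ref{T:main} applies.
\end{proof}

\subsection{\bf A formula of Gross.}
Let $\bG$ be split, simply connected and almost simple over a global function field $k$, and let $d_1, \ldots, d_l$ be the degrees of its Weyl group. Let $S$ and $T$ be disjoint nonempty finite sets of places, and put
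\[ \zeta_{S,T}(s) = \zeta_k(s) \cdot \prod_{v \in S} (1 - q_v^{-s}) \cdot \prod_{v \in T} (1 - q_v^{1-s}). \]
For $v \in T$, let $\theta_v$ be an affine generic character of the pro-$p$ Iwahori subgroup $I_v^+$. Its compact induction is a finite sum of irreducible supercuspidal representations, the simple supercuspidal representations of \cite[\S 9]{GR}.

Gross \cite{Gr} derived the following formula from an assumed form of the trace formula over function fields. The case of $\mathbb P^1$ with two rational points is treated directly in \cite{HNY}.

\begin{cor} \label{C:gross}
One has
\[ \sum_\Pi m(\Pi) \cdot \prod_{v \in T} \dim \Hom_{I_v^+}(\theta_v, \Pi_v) = \prod_{i=1}^l |\zeta_{S,T}(1 - d_i)|, \]
where $\Pi$ runs over the cuspidal representations which are Steinberg at all places of $S$ and $\bG(\mathcal O_v)$-spherical at all $v \notin S \cup T$.
\end{cor}

\begin{proof}
Choose $\infty \in T$, and let $\Sigma$ be compactly induced from $\theta_\infty$. By Mackey's formula, each $\Sigma^U$ is a sum of representations induced from $p$-subgroups of $L/U$, so $\Sigma$ is $p'$-projective. Apply Theorem \ref{T:mult} with $K$ the product of the groups $I_v^+$ for $v \in T \smallsetminus \{\infty\}$ and $\bG(\mathcal O_v)$ for $v \notin S \cup T$, and with $\tau$ the product of the corresponding characters $\theta_v$.

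By strong approximation, a cuspidal representation of $\bG(\A)$ has no trivial local component. By Casselman's theorem \cite[Chap. XI]{BW}, $\EP(\Pi_S)$ is therefore $(-1)^{l|S|}$ if $\Pi_S$ is the Steinberg representation, and is zero otherwise. So the left hand side of Theorem \ref{T:mult} is, up to sign, the sum in the corollary.

For the measure giving $\prod_v \bG(\mathcal O_v)$ volume $1$, the volume of $\bG(k) \backslash \bG(\A)$ is $\prod_i \zeta_k(1-d_i)$ by \cite{H2}. The Euler-Poincar\'e measure of $\bG(\mathcal O_v)$ is $\prod_i (1 - q_v^{d_i - 1})$ by \cite{S1}. Finally, $[\bG(\mathcal O_v) : I_v^+] = \prod_i (q_v^{d_i} - 1)$ and $d(\Sigma) = \vol(I_\infty^+)^{-1}$. Multiplying these factors gives the result.
\end{proof}

\end{document}
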